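\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\lp}[1]{\|#1\|_{\ell_p}}
\newcommand{\lone}[1]{\|#1\|_{\ell_1}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\mar}{mar}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Reweighted Pursuit for Robust Principal Component Analysis:\\
$(1+\epsilon)$-Approximate $\ell_p$ Low Rank Fits in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider robust PCA with no assumption on the data: fit a low rank matrix to an arbitrary matrix $D$ in the entrywise $\ell_1$ norm. The best polynomial time guarantee known to us loses a factor of about $\sqrt r$ against the optimal rank-$r$ fit. We give a deterministic polynomial time algorithm that loses a factor $1+\epsilon$ and returns a matrix of rank $O(r^2/\epsilon^2)$, whatever the dimensions of $D$. The algorithm learns row and column weights under which a nuclear norm relaxation becomes valid. The factor $1+\epsilon$ is obtained for every $\ell_p$ norm, with rank $O(r^{2/p}/\epsilon^2)$ for $p\le2$ and rank linear in $r$, up to logarithms, for $2<p\le\infty$. It is also obtained for the Huber loss and other convex robust losses. In contrast, if the loss counts outliers, no constant factor is possible with any rank polynomial in $r$, assuming subexponential hardness of learning parity with noise.
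\end{abstract}

\section{Introduction}
Robust principal component analysis (RPCA) explains a data matrix $D\in\R^{m\times n}$ as a low rank matrix $L$ plus a matrix $S$ of outliers. Convex relaxation \cite{CLMW,CSPW}, alternating projections \cite{Net} and the accelerated alternating projections of Cai, Cai and Wei \cite{CCW} recover such a pair exactly when $L$ is incoherent and $S$ is sufficiently sparse and well spread. For instance, \cite{CCW} allows at most an $O(1/r^2)$ fraction of outliers in each row and column, where $r=\rank(L)$. These hypotheses cannot be checked from $D$, and the theorems are silent when they fail. Classical PCA has no such defect, since the truncated SVD is the best least squares fit to \emph{every} matrix.

To ask for a robust counterpart, one keeps the rank constraint and measures the outliers in an entrywise norm:
\begin{equation}\label{eq:model}
\OPT=\min_{\rank(L)\le r}\lp{D-L},\qquad \lp{X}=\Big(\sum_{i,j}|X_{ij}|^p\Big)^{1/p}.
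\end{equation}
The case $p=1$ is the standard optimization model for RPCA \cite{KK,GV,SWZ17}. It is NP-hard even for $r=1$ \cite{GV}. For $1<p<2$, any constant factor approximation needs time exponential in a power of $r$, under the small set expansion and exponential time hypotheses \cite{Ban}. Much of the literature therefore lets the output have a larger rank, while still comparing its error with $\OPT$. Even so, the best known polynomial time ratio for $p=1$ is about $\sqrt r$ \cite{MW}, and all known algorithms with a constant ratio take time exponential in $r$. As far as we know, it has been open whether a constant ratio can be reached in polynomial time with rank $\poly(r)$.

This paper makes two contributions. The first answers that question with ratio $1+\epsilon$. The answer extends to every $p\in[1,\infty]$ and to convex robust losses, with ranks that may include logarithms of the dimensions. The second shows that, under a standard cryptographic assumption, the answer is negative when the loss is the number of outliers.

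\subsection{Assumptions}
Nothing is assumed about $D$. We use one condition on losses other than norms, and one complexity assumption for the lower bound.

\paragraph{A1} \emph{The loss $\rho:\R\to[0,\infty)$ is even and convex, vanishes only at $0$, and satisfies $\rho(tx)\le t^2\rho(x)$ for $t\ge1$.}

\smallskip
We write $\rho(X)=\sum_{i,j}\rho(X_{ij})$. The main example is the Huber loss, for which
$\rho(D-L)=\min_S\{\frac12\|D-L-S\|_F^2+\lambda\lone S\}$. This is RPCA with both outliers and dense noise.

\paragraph{A2} \emph{Fix constants $\eta\in(0,1/2)$ and $c>0$, and put $T=2^{c\sqrt d\log d}$. No randomized algorithm running in time $T$ can, for all large $d$, distinguish with advantage $1/T$ between uniform samples in $\mathbb F_2^d\times\mathbb F_2$ and samples $(x,\langle x,s\rangle+e)$. Here the secret $s$ and the points $x$ are uniform in $\mathbb F_2^d$, and the bits $e$ are independent $\mathrm{Bernoulli}(\eta)$.}

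\smallskip
This is subexponential hardness of learning parity with noise. The fastest known algorithm takes time $2^{O(d/\log d)}$ \cite{BKW}.

\subsection{Organization and Notation of the Paper}
Section~\ref{sec:alg} describes the algorithms, states the results and compares them with earlier work. Section~\ref{sec:proofs} contains the proofs, and Section~\ref{sec:disc} lists open questions.

The spectral, Frobenius and nuclear norms are $\|\cdot\|_2$, $\|\cdot\|_F$ and $\|\cdot\|_*$, and $\|X\|_0$ is the number of nonzero entries. The SVD of $X$ truncated to rank $K$ is $\cH_K(X)$. For a set $G$ of rows and a set $H$ of columns, $\Pi_G$ and $\Pi_H$ are the coordinate projections, and $X_{GH}=\Pi_GX\Pi_H$. The array with entries $|X_{ij}|^p$ is $|X|^p$. For an array $P$, the vector $\mar(P)\in\R^{m+n}$ lists its row sums and then its column sums. For matrices $U,V$ with $m$ and $n$ rows, $\lev(U,V)\in\R^{m+n}$ lists the squared norms of the rows of $U$ and then of $V$. The sum of the entries of a nonnegative vector $w$ is $|w|$. The letters $C,C_0$ denote absolute constants, and $0<\epsilon\le1$.

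Throughout, $L$ is an optimal matrix of rank at most $r$ for the loss under discussion, and $S=D-L$. We assume $\rank(D)>2r$, since otherwise $D$ itself is a valid output. As usual, SVDs and convex programs of polynomial size are treated as polynomial time primitives and analyzed as if exact. The inequalities below leave room for rounding errors.

\section{Algorithms and Theoretical Results}\label{sec:alg}
\subsection{Proposed Algorithms}
Let $1\le p\le2$ and $\kappa=1/p-1/2$. For positive weights $w=(a,b)\in\R^m\times\R^n$, define
\[
X^w=\diag(a)^{-\kappa}\,X\,\diag(b)^{-\kappa}.
\]
Take $p=1$ for a moment. If $w$ dominates the absolute row and column sums of $S$, then $\|S^w\|_2\le1$, however the outliers are arranged. The truncated SVD of $D^w$ is then within $O(1)$ of $L^w$ in spectral norm, and hence within $O(r)$ in nuclear norm. This turns \eqref{eq:model} into a convex problem over a nuclear norm ball, and every point of that ball is close in $\ell_1$ to a matrix of rank $O(r^2/\epsilon^2)$.

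The right weights depend on the unknown $S$, so Algorithm~\ref{alg:1} learns them. It runs two tests. Each failed test yields a score vector $z$, a constant fraction of which lies on rows and columns whose weights are too small. Raising the weights along $z$ therefore wastes only a constant factor.

\begin{algorithm}[t]
\caption{Reweighted Pursuit, for $1\le p\le2$}\label{alg:1}
\begin{algorithmic}[1]
\State \textbf{Input:} $r$, $K$, and $D$ scaled so that $1/2\le\OPT\le1$
\State $k=2r$, \ $\theta=k^{1/p-1}$, \ $\tau=k^{1/p}$, \ $w=(1,\dots,1)/(m+n)$
\Loop
\If{$\sigma_k(D^w)>30\theta$}
\State $z=\lev(U,V)/k$, where $U,V$ hold the top $k$ singular vectors of $D^w$
\Else
\State define $L_0$ by $L_0^w=\cH_k(D^w)$
\State let $M_0$ minimize $\Phi(M)=\lp{D-L_0-M}+\|M^w\|_*/\tau$, and put $E=D-L_0-M_0$
\State \textbf{if} $\Phi(M_0)\le100$ \textbf{then} leave the loop
\State compute the SVD $M_0^w=U\Sigma V^T$
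\State $z=\mar(|E|^p)/\lp E^p+\lev(U\Sigma^{1/2},V\Sigma^{1/2})/\|M_0^w\|_*$, \ with $0/0=0$
\EndIf
\State $w=w+\xi z$, where $\xi=\min\{w_l/z_l:z_l>0\}$
\EndLoop
\State $w=w+\mar(|E|^p)$\label{line:last}
\State let $M_1$ minimize $\lp{D-L_0-M}$ subject to $\|M^w\|_*\le250\tau$
\State \textbf{Output:} $\widehat L=L_0+M_2$, where $M_2^w=\cH_K(M_1^w)$
\end{algorithmic}
\end{algorithm}

For $p>2$ the weights can be absorbed into a factorization norm. Define
\begin{equation}\label{eq:gamma}
\gamma_p(M)=\min\Big\{\tfrac12\big\|(\|x_i\|_2^2)_i\big\|_{p/2}+\tfrac12\big\|(\|y_j\|_2^2)_j\big\|_{p/2}\;:\;M_{ij}=\langle x_i,y_j\rangle\Big\}.
\end{equation}
This is a convex program in the Gram matrix of the vectors $x_i,y_j$. Algorithm~\ref{alg:2} maintains a subspace $\cU$ and does not penalize matrices whose columns lie in it. We write $N\prec\cU$ for such a matrix $N$, and put $q=\min\{p,\,2+\log(mn)\}$.

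\begin{algorithm}[t]
\caption{Subspace Pursuit, for $2<p\le\infty$}\label{alg:2}
\begin{algorithmic}[1]
\State \textbf{Input:} $D$, $r$, $\epsilon$
\State $\cU=$ column space of $\cH_r(D)$, \ $T=\lceil\log_2\sqrt{mn}\,\rceil$
\For{$t=1,\dots,T+1$}
\State $\delta=1/2$ if $t\le T$, and $\delta=\epsilon/5$ otherwise; \ $K=\lceil C_0qr/\delta^2\rceil$
\State let $N\prec\cU$ and $M$ minimize $\lp{D-N-M}+\delta r^{-1/2}\gamma_p(M)$
\State let $M=XY^T$ attain the minimum in \eqref{eq:gamma}
\Repeat{} $\widehat M=XWW^TY^T/K$, with $W$ a standard Gaussian matrix having $K$ columns
\Until{$\lp{M-\widehat M}\le\delta r^{-1/2}\gamma_p(M)$}
\State $\cU=\cU+{}$column space of $\widehat M$
\EndFor
\State \textbf{Output:} $\widehat L=N+\widehat M$
\end{algorithmic}
\end{algorithm}

\subsection{Theoretical Guarantees}
\begin{theorem}[Main result]\label{thm:main}
Let $1\le p\le2$. For every $D$ and all integers $r,K\ge1$, a deterministic polynomial time algorithm returns $\widehat L$ with
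\[
\rank(\widehat L)\le2r+K,\qquad \lp{D-\widehat L}\le\Big(1+\frac{Cr^{1/p}}{\sqrt K}\Big)\OPT.
\]
In particular, the ratio $1+\epsilon$ is attained with rank $O(r^{2/p}/\epsilon^2)$.
\end{theorem}

\begin{theorem}[Large exponents]\label{thm:large}
Let $2<p\le\infty$. For every $D$, Algorithm~\ref{alg:2} runs in expected polynomial time and returns $\widehat L$ with
\[
\rank(\widehat L)\le Cqr\big(\log(mn)+\epsilon^{-2}\big),\qquad\lp{D-\widehat L}\le(1+\epsilon)\OPT.
\]
\end{theorem}

The next two results accept a larger polynomial rank in return for a more general loss, or for a running time linear in $mn$.

\begin{theorem}[Robust losses]\label{thm:rho}
Let $\rho$ satisfy A1 and be efficiently computable. For every $D$, a randomized polynomial time algorithm returns $\widehat L$ of rank $\poly(r,\log(mn),1/\epsilon)$ such that, with probability at least $0.9$,
\[
\rho(D-\widehat L)\le(1+\epsilon)\min_{\rank(L')\le r}\rho(D-L').
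\]
\end{theorem}

\begin{theorem}[Fast version]\label{thm:fast}
Let $p=1$. For every $D$, a randomized algorithm running in time $mn\cdot\poly(r,\log(mn),1/\epsilon)$ returns $\widehat L$ of rank $\poly(r,\log(mn),1/\epsilon)$ such that $\lone{D-\widehat L}\le(1+\epsilon)\OPT$ with probability at least $0.9$.
\end{theorem}

After initialization, the algorithm of Theorem~\ref{thm:fast} only alternates soft thresholding with a rank-one SVD. The last result shows that the $\ell_1$ norm cannot be replaced by the number of outliers, which is the sparsity measure used in \cite{Net,CCW}.

\begin{theorem}[Counting outliers is hard]\label{thm:hard}
Assume A2, and let $\alpha,c\ge1$ be constants. No randomized polynomial time algorithm, given $D\in\{0,1\}^{n\times n}$ and $r$, returns with probability at least $2/3$ a real matrix $\widehat L$ with
\[
\rank(\widehat L)\le r^c,\qquad\|D-\widehat L\|_0\le\alpha\min_{\rank(L')\le r}\|D-L'\|_0.
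\]
\end{theorem}

\subsection{Related Work}
The recovery theory of RPCA \cite{CLMW,CSPW,Net,CCW} identifies a planted pair $(L,S)$ under structural hypotheses. Recent analyses of the factorized $\ell_1$ objective \cite{GLM,CLL} are also for structured inputs. Our conclusions concern the objective value and hold for all inputs, so they complement that theory and do not imply exact recovery.

Table~\ref{tab} lists the closest worst-case results. Song, Woodruff and Zhong \cite{SWZ17} gave the first provable approximation for $p=1$. Column subset selection was developed in \cite{Chi,SWZ19,MW,WY} and gave the previous best polynomial time ratios. Mahankali and Woodruff \cite{MW} also showed that, for $p=1$, selecting $r\operatorname{polylog}(r)$ columns cannot beat $\sqrt r$ by more than logarithmic factors. With $K=r$, Theorem~\ref{thm:main} matches their ratio with rank $3r$ and no logarithms. Increasing $K$ then brings the ratio down to $1+\epsilon$.

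\begin{table}[t]
\centering
\caption{Worst-case guarantees. The notation $\widetilde O$ hides powers of $\log(mn)$.}\label{tab}
\medskip
\begin{tabular}{|l|c|c|c|c|}
\hline
& Loss & Ratio & Output rank & Time\\\hline
\cite{SWZ17} & $p=1$ & $\poly(r)\log n$ & $r$ & polynomial\\
\cite{Chi} & $p\ge1$ & $O(r)$ & $\widetilde O(r)$ & polynomial\\
\cite{MW} & $1\le p<2$ & $\widetilde O(r^{1/p-1/2})$ & $\widetilde O(r)$ & polynomial\\
\cite{WY} & $p>2$ & $\widetilde O(r^{1/2-1/p})$ & $\widetilde O(r)$ & polynomial\\
\cite{WY} & Huber & $\widetilde O(r)$ & $\widetilde O(r)$ & polynomial\\
\cite{Ban} & $0<p<2$ & $1+\epsilon$ & $r$ & $(mn)^{\poly(r/\epsilon)}$\\
\cite{MW} & $1\le p<2$ & $1+\epsilon$ & $3r$ & $2^{\poly(r/\epsilon)}+\poly(mn)$\\\hline
Theorem~\ref{thm:main} & $1\le p\le2$ & $1+\epsilon$ & $O(r^{2/p}/\epsilon^2)$ & polynomial\\
Theorem~\ref{thm:large} & $p>2$ & $1+\epsilon$ & $\widetilde O(r/\epsilon^2)$ & polynomial\\
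Theorem~\ref{thm:rho} & Huber & $1+\epsilon$ & $\widetilde O(\poly(r/\epsilon))$ & polynomial\\\hline
\end{tabular}
\end{table}

Several ingredients are borrowed. Nuclear norms weighted by marginals appear in \cite{SS}, and reweighting by leverage scores in \cite{Coh}. The bound on the total weight follows the accounting of filters in robust statistics \cite{DKK}. Solving a factorization norm program and rounding by a random projection is the method of Lee and Shraibman \cite{LS} for the approximate rank of sign matrices. Leaving a known subspace unpenalized is close in spirit to the tangent space step of \cite{CCW}. The initialization in Theorem~\ref{thm:rho} is that of \cite{Chi,SWZ19}. Theorem~\ref{thm:fast} uses the Frank--Wolfe method \cite{Jag}, and Theorem~\ref{thm:hard} uses the interpolation idea of Alman and Williams \cite{AW}.

\section{Proofs}\label{sec:proofs}
We use three standard facts. If $X=Y+Z$ has rank at most $k$, then pairing $X$ with its polar factor gives
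\begin{equation}\label{eq:nuc}
\|X\|_*\le k\|Y\|_2+\sqrt k\,\|Z\|_F.
\end{equation}
Since $\sigma_{K+1}(X)\le\|X\|_*/K$, we have
\begin{equation}\label{eq:trunc}
\|X-\cH_K(X)\|_F\le\|X\|_*/\sqrt K.
\end{equation}
Finally, if $P$ is a nonnegative array with $\mar(P)\le(a,b)$, then Cauchy--Schwarz gives Schur's test
\begin{equation}\label{eq:schur}
|Y_{ij}|\le P_{ij}/\sqrt{a_ib_j}\ \text{ for all }i,j\quad\Longrightarrow\quad\|Y\|_2\le1.
\end{equation}

The following lemma lets us use the residual of a known fit in place of the unknown $S$.

\begin{lemma}\label{lem:exchange}
For nonnegative arrays $P$ and $Q$ of the same size, there are $G$ and $H$ such that
\[
\sum_{(i,j)\in G\times H}P_{ij}+\sum_{(i,j)\notin G\times H}Q_{ij}\le\sum_{i,j}P_{ij},\qquad\mar(P_{GH})\le\mar(Q).
\]
\end{lemma}
\begin{proof}
Choose $G,H$ to minimize the left side of the first inequality. Comparison with the full index sets proves that inequality. Deleting a row $i$ from $G$ cannot lower the minimum, so $\sum_{j\in H}P_{ij}\le\sum_{j\in H}Q_{ij}$. The same holds for columns.
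\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
The proof has three steps.
\begin{itemize}
\item On rows and columns with adequate weights, $L$ is close to $L_0$ in the weighted nuclear norm (Lemmas~\ref{lem:scale} and~\ref{lem:anchor}).
\item A failed test points to inadequate weights, so the loop ends with bounded total weight (Lemmas~\ref{lem:test1}--\ref{lem:stop}).
\item The last convex program has value at most $\OPT$, and truncating its solution costs little.
\end{itemize}
We assume $1/2\le\OPT\le1$ until the end of the proof. The numbers $k,\theta,\tau$ are those of Algorithm~\ref{alg:1}. Note that $k^\kappa=\sqrt k\,\theta$ and $k\theta=\tau$.

\begin{lemma}\label{lem:scale}
Let $w=(a,b)$ be positive with $|w|\ge1$.
\begin{enumerate}
\item[(i)] Every $X$ satisfies $\lp X\le|w|\,\|X^w\|_F$.
\item[(ii)] If $\mar(|X|^p)\le w$ and $\lp X\le1$, then $X^w=Y+Z$ with $\|Y\|_2\le\theta$ and $\|Z\|_F\le\sqrt k\,\theta$.
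\end{enumerate}
\end{lemma}
\begin{proof}
H\"older's inequality gives $\lp X\le(|a||b|)^\kappa\|X^w\|_F$, and $\kappa\le1/2$. This proves (i).

For (ii), put $N_{ij}=|X_{ij}|^p/(a_ib_j)$, so that $|X^w_{ij}|=\sqrt{a_ib_j}\,N_{ij}^{1/p}$. Let $Y$ consist of the entries of $X^w$ with $N_{ij}>k$, and let $Z$ consist of the rest. Then
\[
|Y_{ij}|\le k^{1/p-1}\frac{|X_{ij}|^p}{\sqrt{a_ib_j}},\qquad Z_{ij}^2\le k^{2/p-1}|X_{ij}|^p.
\]
Apply \eqref{eq:schur} to the first inequality and sum the second.
\end{proof}

\begin{lemma}\label{lem:anchor}
Suppose that $\rank(L_0)\le k$, $\|(D-L_0)^w\|_2\le30\theta$ and $\mar(|S_{GH}|^p)\le w$. Then $\|(L-L_0)^w_{GH}\|_*\le50\tau$.
\end{lemma}
\begin{proof}
The matrix $(L-L_0)^w_{GH}=(D-L_0)^w_{GH}-S^w_{GH}$ has rank at most $3k/2$. By Lemma~\ref{lem:scale}(ii) and \eqref{eq:nuc}, its nuclear norm is at most $\frac32k\cdot31\theta+\sqrt{3/2}\,k\theta\le50\tau$.
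\end{proof}

Put $s=\mar(|S|^p)$, so that $|s|\le2$. Call a row or column $l$ \emph{deficient} if $w_l<s_l$. In the next two lemmas, $G$ and $H$ are the rows and columns that are not deficient. Thus $\mar(|S_{GH}|^p)\le w$.

\begin{lemma}\label{lem:test1}
If $\sigma_k(D^w)>30\theta$, then the vector $z$ of Algorithm~\ref{alg:1} has mass more than $1/100$ on the deficient indices.
\end{lemma}
\begin{proof}
Put $\sigma=\sigma_k(D^w)$ and write $D^w=U\Sigma V^T+T$, where $U^TT=0$, $TV=0$ and $\|T\|_2\le\sigma$. Suppose the claim fails, that is,
\begin{equation}\label{eq:lev}
\|\Pi_{G^c}U\|_F^2+\|\Pi_{H^c}V\|_F^2\le k/100.
\end{equation}
Let $P=U^T\Pi_GU$ and $Q=V^T\Pi_HV$. Since $U^TT=0$ and $TV=0$,
\[
U^TD^w_{GH}V=P\Sigma Q+F,\qquad F=U^T\Pi_{G^c}T\,\Pi_{H^c}V,\qquad\|F\|_F\le\sigma\sqrt k/10.
\]
The eigenvalues of $P$ and $Q$ lie in $[0,1]$, and by \eqref{eq:lev} at most $k/50$ of them in total are below $1/2$. Raise these to $1$, obtaining $P'$ and $Q'$. Then $P'\Sigma Q'-P\Sigma Q$ has rank at most $k/50$, and all $k$ singular values of $P'\Sigma Q'$ are at least $\sigma/4$. Now
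\[
P'\Sigma Q'=\big[U^TL^w_{GH}V+P'\Sigma Q'-P\Sigma Q\big]+U^TS^w_{GH}V-F.
\]
The bracket has rank at most $r+k/50=0.52k$. The matrix $U^TS^w_{GH}V$ is $k\times k$, so its Frobenius norm is at most $2\sqrt k\,\theta$ by Lemma~\ref{lem:scale}(ii). The Eckart--Young theorem gives
\[
\tfrac14\sigma\sqrt{0.48k}\le2\sqrt k\,\theta+\sigma\sqrt k/10.
\]
Hence $\sigma<28\theta$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:test2}
If $\sigma_k(D^w)\le30\theta$ and $\Phi(M_0)>100$, then the vector $z$ of Algorithm~\ref{alg:1} has mass more than $1/100$ on the deficient indices.
\end{lemma}
\begin{proof}
Suppose not. Let $M'$ agree with $L-L_0$ on $G\times H$ and with $M_0$ elsewhere:
\begin{equation}\label{eq:hybrid}
M'=(L-L_0)_{GH}+\Pi_{G^c}M_0+\Pi_GM_0\Pi_{H^c}.
\end{equation}
The residual $D-L_0-M'$ equals $S$ on $G\times H$ and $E$ elsewhere. By the first term of $z$, the entries outside $G\times H$ carry at most $1/100$ of $\lp E^p$. As $p\le2$,
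\[
\lp{D-L_0-M'}\le1+\lp E/10.
\]
By the second term of $z$,
\[
\|\Pi_{G^c}M_0^w\|_*\le\|\Pi_{G^c}U\Sigma^{1/2}\|_F\,\|V\Sigma^{1/2}\|_F\le\|M_0^w\|_*/10,
\]
and the same bound holds for $\Pi_GM_0^w\Pi_{H^c}$. With Lemma~\ref{lem:anchor}, this gives
$\Phi(M_0)\le\Phi(M')\le51+\Phi(M_0)/5$. Hence $\Phi(M_0)<64$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:stop}
The loop keeps $|w|\le1601$ and makes at most $(m+n)\log_2(1601(m+n))$ updates.
\end{lemma}
\begin{proof}
We always have $|z|\le4$. By Lemmas~\ref{lem:test1} and~\ref{lem:test2}, at least $1/400$ of the weight added in an update goes to indices that were deficient before it. An update at most doubles each weight, so index $l$ receives at most $2s_l$ in all the updates at which it is deficient. The total weight added is therefore at most $400\cdot2|s|\le1600$. Each update doubles at least one weight, and every weight starts at $1/(m+n)$.
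\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
When the loop ends, $\lp E\le100$, $\|M_0^w\|_*\le100\tau$ and $\|(D-L_0)^w\|_2\le30\theta$. Increasing $w$ multiplies each weighted matrix by contractions, so these bounds survive line~\ref{line:last}. After that line, $\mar(|E|^p)\le w$ and $|w|\le1601+2\cdot100^2\le C$.

Take $G,H$ from Lemma~\ref{lem:exchange} with $P=|S|^p$ and $Q=|E|^p$, and define $M'$ by \eqref{eq:hybrid}. Then $\lp{D-L_0-M'}\le\OPT$ and $\mar(|S_{GH}|^p)\le w$. By Lemma~\ref{lem:anchor},
\[
\|(M')^w\|_*\le50\tau+2\cdot100\tau.
\]
So $M'$ is feasible for the last program, and $\lp{D-L_0-M_1}\le\OPT$. By Lemma~\ref{lem:scale}(i) and \eqref{eq:trunc},
\[
\lp{M_1-M_2}\le|w|\,\frac{250\tau}{\sqrt K}\le\frac{Cr^{1/p}}{\sqrt K}\,\OPT.
\]
The triangle inequality gives the error bound, and $\rank(L_0+M_2)\le2r+K$.

It remains to find the scale. The number $\nu=\|D-\cH_r(D)\|_F$ satisfies $\nu\le\OPT\le\sqrt{mn}\,\nu$. Run the algorithm on $D/(2^j\nu)$ for $0\le j\le\lceil\log_2\sqrt{mn}\,\rceil$, abandon a run if $|w|$ exceeds $1601$ inside the loop, and keep the best rescaled output. One of these runs has $1/2\le\OPT\le1$, and every run makes polynomially many updates.
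\end{proof}

\subsection{Proof of Theorem \ref{thm:large}}
Write $\dist(X,\cU)=\min_{N\prec\cU}\lp{X-N}$. The point of the next lemma is that its bound does not depend on the dimension of $\cU$.

\begin{lemma}\label{lem:minimax}
If $\rank(L)\le r$, then $\min_{N\prec\cU}\gamma_p(L-N)\le\sqrt r\,\dist(L,\cU)$.
\end{lemma}
\begin{proof}
Let $\mathcal Z$ be the convex set of positive semidefinite matrices of order $m+n$ whose upper right block is $L-N$ for some $N\prec\cU$. Let $p^*$ be the exponent conjugate to $p/2$, and let $a,b$ range over the nonnegative parts of the unit balls of $\ell_{p^*}$. By the minimax theorem, the left side equals
\[
\max_{a,b}\ \inf_{Z\in\mathcal Z}\ \tfrac12\Big(\sum_ia_iZ_{ii}+\sum_jb_jZ_{m+j,m+j}\Big).
\]
First let $a,b$ be positive, and put $A=\diag(a)^{1/2}$ and $B=\diag(b)^{1/2}$. Choose $N\prec\cU$ so that $ANB$ is the columnwise orthogonal projection of $ALB$ onto $A\cU$. Then $A(L-N)B$ has rank at most $r$. Its balanced factorization shows that the infimum is at most $\|A(L-N)B\|_*$. For every $N'\prec\cU$, H\"older's inequality gives
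\[
\|A(L-N)B\|_*\le\sqrt r\,\|A(L-N')B\|_F\le\sqrt{r\|a\|_{p^*}\|b\|_{p^*}}\;\lp{L-N'}.
\]
The infimum is monotone in $(a,b)$. Weights with zero entries are therefore handled by adding a small constant and letting it tend to zero.
\end{proof}

\begin{lemma}\label{lem:round}
For $K\ge q$, the matrix $\widehat M$ of Algorithm~\ref{alg:2} satisfies $\E\lp{M-\widehat M}\le C\sqrt{q/K}\,\gamma_p(M)$.
\end{lemma}
\begin{proof}
Write $\widehat M_{ij}-M_{ij}=\|x_i\|_2\|y_j\|_2\,\zeta_{ij}$. Each $\zeta_{ij}$ is an average of $K$ independent centered variables of bounded subexponential norm. Bernstein's inequality gives $(\E|\zeta_{ij}|^q)^{1/q}\le C\sqrt{q/K}$. The array $(\|x_i\|_2\|y_j\|_2)$ has $\ell_p$ norm at most $\gamma_p(M)$, by the arithmetic-geometric mean inequality. If $q=p$, sum the $p$th moments and use Jensen's inequality. Otherwise use $\E\max_{i,j}|\zeta_{ij}|\le(mn)^{1/q}C\sqrt{q/K}$ and $(mn)^{1/q}\le e$.
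\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
For large $C_0$, Lemma~\ref{lem:round} and Markov's inequality show that each draw of $W$ is accepted with probability at least $1/2$. Let $e_t=\dist(D,\cU)$ after round $t$. We have $\dist(L,\cU)\le e_{t-1}+\OPT$ at the start of round $t$. By Lemma~\ref{lem:minimax},
\[
e_t\le\lp{D-N-\widehat M}\le\lp{D-N-M}+\delta r^{-1/2}\gamma_p(M)\le\OPT+\delta(e_{t-1}+\OPT).
\]
Initially $e_0\le\|D-\cH_r(D)\|_F\le\|S\|_F\le\sqrt{mn}\,\OPT$. Hence $e_T\le3\,\OPT+2^{-T}e_0\le4\,\OPT$, and the last round has error at most $(1+\epsilon)\OPT$. The output has its columns in $\cU$, and $\dim\cU\le r+CqrT+Cqr/\epsilon^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rho}}
Here $\OPT=\rho(S)$. Assumption A1 and convexity give, for $t\ge0$ and $0<\delta<1$,
\begin{equation}\label{eq:rho}
\rho(tx)\le(t+t^2)\rho(x),\qquad\rho(x+y)\le\frac{\rho(x)}{1-\delta}+\frac{\rho(y)}{\delta},\qquad\rho\Big(\sum_{l=1}^hx_l\Big)\le h\sum_{l=1}^h\rho(x_l).
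\end{equation}

\paragraph{(i) Initialization.} We find $L_0$ of rank $r_0=O(r\log n)$ with $\rho(D-L_0)\le\Lambda\,\OPT$, where $\Lambda=O(r^2\log n)$. The argument is from \cite{Chi,SWZ19}.

Let $J$ be the set of columns not yet fitted, and draw $j_0,\dots,j_{2r}$ independently and uniformly from $J$. Among these columns of $L$, choose a basis of their span of maximum volume, breaking ties at random. By Cramer's rule, the other columns are combinations of the basis with coefficients in $[-1,1]$. By symmetry, position $0$ lies outside the basis with probability more than $1/2$. In that case the same coefficients fit column $j_0$ of $D$ by columns $j_1,\dots,j_{2r}$ of $D$. By \eqref{eq:rho}, the loss is at most $(r+1)\sum_{l=0}^{2r}\rho(Se_{j_l})$. By Markov's inequality, this bound exceeds $24r^2\OPT/|J|$ with probability at most $1/4$.

So, with probability at least $1/7$ over $j_1,\dots,j_{2r}$, an eighth of the columns in $J$ have regression loss at most $24r^2\OPT/|J|$. Take the best of $O(\log n)$ trials and remove the $\lceil|J|/8\rceil$ cheapest columns, at total loss at most $24r^2\OPT$. After $O(\log n)$ rounds $J$ is empty.

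\paragraph{(ii) Strips.} Put $R=D-L_0$ and $\delta=\epsilon/4$. Rows of $R$ with loss at most $\delta\rho(R)/(\Lambda m)$ are left uncorrected, at total cost at most $\delta\,\OPT$. Split the other rows into $O(\log(m\Lambda/\delta))$ strips, within each of which the row losses differ by a factor of at most $2$.

Fix a strip, and restrict all matrices to it. Suppose it has $m'$ rows, total loss $T$ and column losses $b_j$. Columns with $b_j=0$ need no correction and are discarded. Define $\theta_j>0$ by $\rho(\theta_j)=b_j/m'$, and put
\[
\pi_j=b_j/T,\qquad M^\circ_{ij}=\sqrt{\pi_j/m'}\;M_{ij}/\theta_j.
\]
Apply Lemma~\ref{lem:exchange} to the entrywise losses of $S$ and $R$, and let $M=(L-L_0)_{GH}=R_{GH}-S_{GH}$. Then $\rho(R-M)\le\rho(S)$ on the strip. By convexity, each row of $M/2$ has loss at most $2T/m'$, and column $j$ has loss at most $b_j$. Also by convexity, $N_{ij}=|M_{ij}|/(2\theta_j)$ satisfies $N_{ij}\le1+\rho(M_{ij}/2)/\rho(\theta_j)$. Therefore
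\[
\frac1{m'}\sum_iN_{ij}\le2,\qquad\sum_j\pi_jN_{ij}\le3.
\]
Cauchy--Schwarz gives $\|M^\circ\|_2\le2\sqrt6$, so $\|M^\circ\|_*\le5(r+r_0)$.

\paragraph{(iii) Correction.} On each strip, let $M_1$ minimize $\rho(R-M)$ subject to $\|M^\circ\|_*\le5(r+r_0)$, and let $M_2^\circ=\cH_K(M_1^\circ)$. By \eqref{eq:trunc}, some $K=\poly(r,\log n,1/\epsilon)$ ensures that $\Delta=M_1-M_2$ satisfies $\|\Delta^\circ\|_F\le\phi:=\delta^2/(2\Lambda)$. With $t_{ij}=|\Delta_{ij}|/\theta_j$, \eqref{eq:rho} gives
\[
\rho(\Delta)\le T\sum_{i,j}\frac{\pi_j}{m'}\,(t_{ij}+t_{ij}^2)\le T(\phi+\phi^2)\le2\phi T.
\]
Let $\widehat L$ be $L_0$ plus the corrections $M_2$ of all strips. Its rank is as claimed, and by \eqref{eq:rho},
\[
\rho(D-\widehat L)\le\delta\,\OPT+\frac{\OPT}{1-\delta}+\frac{2\phi\Lambda}{\delta}\,\OPT\le(1+\epsilon)\OPT.\tag*{\qed}
\]

\subsection{Proof of Theorem \ref{thm:fast}}
The algorithm of \cite{SWZ17} runs in time $O(mn)+(m+n)\poly(r)$. With constant probability it returns $L_0$ of rank at most $r$ with $\lone{D-L_0}\le\Lambda\,\OPT$, where $\Lambda=\poly(r)\log n$. We keep the best of a constant number of runs. Put $R=D-L_0$, $T=\lone R$ and $w=(a,b)=\mar(|R|)$, discarding zero rows and columns of $R$.

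Apply Lemma~\ref{lem:exchange} to $|S|$ and $|R|$, and let $M'=R_{GH}-S_{GH}$. Then $\lone{R-M'}\le\OPT$, $\rank(M')\le2r$ and $\mar(|M'|)\le2w$. By \eqref{eq:schur}, $\|(M')^w\|_*\le4r$.

For $\beta>0$, consider the smoothed objective
\[
f(M^w)=\sum_{i,j}\min_{s\in\R}\Big\{|s|+\frac{(R_{ij}-M_{ij}-s)^2}{2\beta a_ib_j}\Big\}.
\]
The inner minimizers are given by soft thresholding, and $0\le\lone{R-M}-f(M^w)\le\beta T^2/2$. The function $f$ is convex, and its gradient is $1/\beta$-Lipschitz in the Frobenius norm. The entries of the gradient are at most $\sqrt{a_ib_j}$ in magnitude, so its spectral norm is at most $T$.

Run $K$ Frank--Wolfe steps from zero on the nuclear norm ball of radius $4r$, with step sizes $\mu_t=2/(t+2)$. Each step needs a leading singular pair of the gradient. The randomized power method finds one with relative error $1/\sqrt K$ in time $mn\cdot\poly(K,\log(mn))$, with failure probability at most $1/(100K)$ \cite{KW}. Each linear subproblem is thus solved to within $\zeta=4rT/\sqrt K$. By smoothness and convexity, the optimality gaps satisfy
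\[
g_{t+1}\le(1-\mu_t)g_t+\mu_t\zeta+\mu_t^2(8r)^2/(2\beta).
\]
Induction gives $g_K\le\zeta+2(8r)^2/(\beta(K+2))$. With $\beta=r/(T\sqrt K)$, the final iterate $M$ has rank at most $K$ and
\[
\lone{R-M}\le\OPT+CrT/\sqrt K.
\]
Take $K=\lceil(Cr\Lambda/\epsilon)^2\rceil$ and $\widehat L=L_0+M$.\qed

\subsection{Proof of Theorem \ref{thm:hard}}
Suppose such an algorithm exists, and put $\eta=1/(100\alpha)$. For a large integer $d$, set
\[
h=\big\lceil\sqrt{2d\log(2/\eta)}\,\big\rceil,\qquad r=(d+1)^h,\qquad n=\lceil r^{2c}\rceil=2^{O(\sqrt d\log d)}.
\]
Draw $x_1,\dots,x_n,y_1,\dots,y_n$ uniformly from $\{0,1\}^d$. Let $D_{ij}=\langle x_i,y_j\rangle+e_{ij}\bmod2$, with independent $\mathrm{Bernoulli}(\eta)$ bits $e_{ij}$. Replace the columns by uniform ones, one at a time. This hybrid argument and A2 show that no $\poly(n)$ time algorithm distinguishes $D$ from a uniform Boolean matrix with constant advantage.

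By Hoeffding's inequality, the integer $\langle x_i,y_j\rangle$ lies within $h/2$ of $d/4$ with probability at least $1-\eta$. Let $g$ be a real polynomial of degree at most $h$ that equals $z\bmod2$ at the integers $z$ of this interval. Expanding in monomials of $x_i$ shows that $L'_{ij}=g(\langle x_i,y_j\rangle)$ has real rank at most $r$. Moreover $\E\|D-L'\|_0\le2\eta n^2$, so $\|D-L'\|_0\le20\eta n^2$ with probability at least $0.9$. With probability at least $0.6$, the algorithm therefore returns $\widehat L$ with
\begin{equation}\label{eq:accept}
\rank(\widehat L)\le\sqrt n,\qquad\|D-\widehat L\|_0\le n^2/5.
\end{equation}

For uniform $D$, such a matrix exists with probability $o(1)$. Indeed, $u\ge v$ polynomials of degree at most $2$ in $v$ variables have at most $\binom{2u+v}{v}$ zero patterns \cite{RBG}. Apply this to the $n^2$ polynomials $\widehat L_{ij}-1$ in the $2n\lfloor\sqrt n\rfloor$ entries of the factors of $\widehat L$. It shows that there are only $2^{o(n^2)}$ Boolean matrices $(\mathbf 1[\widehat L_{ij}=1])$. If \eqref{eq:accept} holds, then $D$ is within Hamming distance $n^2/5$ of one of them, and each such ball has at most $2^{0.73n^2}$ points. Testing \eqref{eq:accept} thus distinguishes the two distributions, contradicting A2.\qed

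\section{Discussion and Future Directions}\label{sec:disc}
Once a polynomially larger rank is allowed, robust PCA with a convex entrywise loss can be solved almost optimally on every input, in polynomial time. Under A2, the same relaxation does not make the outlier count tractable.

Three questions remain. The first is the right exponent of $r$ for $p=1$, which lies between $1$ and $2$. We have no computational lower bound above $1$. However, Walsh--Hadamard matrices of order $n$ are close in $\ell_1$ to rank $n^{1-\delta}$ for some $\delta>0$, despite their flat spectrum \cite{Mal}. This suggests that spectral methods cannot reach a linear rank. The second is the range $0<p<1$, which lies between our positive and negative results. The third is practical. Our constants are not optimized and we report no experiments. It would be useful to attain the rank of Theorem~\ref{thm:main} with iterations as cheap as those of \cite{CCW}.

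\begin{thebibliography}{99}
\small
\bibitem{AW} J. Alman and R. Williams. Probabilistic rank and matrix rigidity. STOC, 2017.
\bibitem{Ban} F. Ban, V. Bhattiprolu, K. Bringmann, P. Kolev, E. Lee and D. P. Woodruff. A PTAS for $\ell_p$-low rank approximation. SODA, 2019.
\bibitem{BKW} A. Blum, A. Kalai and H. Wasserman. Noise-tolerant learning, the parity problem, and the statistical query model. J. ACM 50, 2003.
\bibitem{CCW} H. Cai, J.-F. Cai and K. Wei. Accelerated alternating projections for robust principal component analysis. JMLR 20, 2019. arXiv:1711.05519.
\bibitem{CLL} Z. Cai, L. Lai and T. Li. Global convergence of the subgradient method for robust signal recovery. arXiv:2601.10062, 2026.
\bibitem{CLMW} E. J. Cand\`es, X. Li, Y. Ma and J. Wright. Robust principal component analysis? J. ACM 58, 2011.
\bibitem{CSPW} V. Chandrasekaran, S. Sanghavi, P. A. Parrilo and A. S. Willsky. Rank-sparsity incoherence for matrix decomposition. SIAM J. Optim. 21, 2011.
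\bibitem{Chi} F. Chierichetti, S. Gollapudi, R. Kumar, S. Lattanzi, R. Panigrahy and D. P. Woodruff. Algorithms for $\ell_p$ low-rank approximation. ICML, 2017.
\bibitem{Coh} M. B. Cohen, Y. T. Lee, C. Musco, C. Musco, R. Peng and A. Sidford. Uniform sampling for matrix approximation. ITCS, 2015.
\bibitem{DKK} I. Diakonikolas, G. Kamath, D. M. Kane, J. Li, A. Moitra and A. Stewart. Robust estimators in high dimensions without the computational intractability. FOCS, 2016.
\bibitem{GV} N. Gillis and S. A. Vavasis. On the complexity of robust PCA and $\ell_1$-norm low-rank matrix approximation. Math. Oper. Res. 43, 2018.
\bibitem{GLM} P. Gong, L. Lai and J. Ma. Certifying optimality in nonconvex robust PCA. arXiv:2601.21333, 2026.
\bibitem{Jag} M. Jaggi. Revisiting Frank--Wolfe: projection-free sparse convex optimization. ICML, 2013.
\bibitem{KK} Q. Ke and T. Kanade. Robust $L_1$ norm factorization in the presence of outliers and missing data by alternative convex programming. CVPR, 2005.
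\bibitem{KW} J. Kuczy\'nski and H. Wo\'zniakowski. Estimating the largest eigenvalue by the power and Lanczos algorithms with a random start. SIAM J. Matrix Anal. Appl. 13, 1992.
\bibitem{LS} T. Lee and A. Shraibman. An approximation algorithm for approximation rank. CCC, 2009.
\bibitem{MW} A. V. Mahankali and D. P. Woodruff. Optimal $\ell_1$ column subset selection and a fast PTAS for low rank approximation. SODA, 2021.
\bibitem{Mal} Yu. Malykhin. Matrix and tensor rigidity and $L_p$-approximation. J. Complexity 72, 2022.
\bibitem{Net} P. Netrapalli, U. N. Niranjan, S. Sanghavi, A. Anandkumar and P. Jain. Non-convex robust PCA. NeurIPS, 2014.
\bibitem{RBG} L. R\'onyai, L. Babai and M. K. Ganapathy. On the number of zero-patterns of a sequence of polynomials. J. Amer. Math. Soc. 14, 2001.
\bibitem{SS} R. Salakhutdinov and N. Srebro. Collaborative filtering in a non-uniform world: learning with the weighted trace norm. NeurIPS, 2010.
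\bibitem{SWZ17} Z. Song, D. P. Woodruff and P. Zhong. Low rank approximation with entrywise $\ell_1$-norm error. STOC, 2017.
\bibitem{SWZ19} Z. Song, D. P. Woodruff and P. Zhong. Towards a zero-one law for column subset selection. NeurIPS, 2019.
\bibitem{WY} D. P. Woodruff and T. Yasuda. New subset selection algorithms for low rank approximation: offline and online. STOC, 2023.
\end{thebibliography}
\end{document}
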